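# The semidefinite relaxation of graph matching is exact at constant noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the standard semidefinite relaxation of the quadratic assignment problem returns the hidden permutation in the correlated Gaussian Wigner model at a constant noise level, and fails at a larger constant. This answers a question of Ling, whose guarantee required noise of order 1/(n⁴ log n). Exactness also holds for Erdős–Rényi graphs of any polynomial average degree, even if an adversary changes a constant fraction of the edges at every vertex. For such a graph, the relaxation also approximates the edit distance to every other graph within a constant factor.

## 1. Introduction

Given symmetric n×n matrices A and B, graph matching asks for a permutation matrix X maximizing $\sum X_{ij}X_{kl}A_{ik}B_{jl}$. The relaxation of Zhao, Karisch, Rendl and Wolkowicz [20], in the form given by Povh and Rendl [17], replaces $X_{ij}X_{kl}$ by a variable $Y_{ij,kl}$:

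$$\mathrm{SDP}(A,B):\qquad \max\ \sum_{i,j,k,l}Y_{ij,kl}A_{ik}B_{jl}$$

subject to

$$Y\succeq0,\quad Y\ge0,\quad \sum_jY_{ij,kj}=\delta_{ik},\quad \sum_iY_{ij,il}=\delta_{jl},\quad \sum_{i,j,k,l}Y_{ij,kl}=n^2 .$$

The program is equivariant under relabelling, so we take the hidden permutation to be the identity. We call the program **exact** if its unique optimum is $Y^{\rm id}_{ij,kl}=\delta_{ij}\delta_{kl}$.

In the correlated Wigner model, B = A + σZ, where A and Z are independent GOE matrices with off-diagonal variance 1/n. Ling [10] observed numerically that the relaxation is exact for σ of constant order, and posed the problem of proving this.

### Previous results

- **This relaxation.** The best exactness guarantee I know is σ ≲ 1/(n⁴ log n), from [10].
- **Other convex relaxations.** The minimizer of the doubly stochastic relaxation stays close to the hidden permutation up to $\sigma=n^{-1/2+o(1)}$ and no further [19, 14]. The regularized relaxation of Fan, Mao, Wu and Xu [6] succeeds after rounding for σ ≲ 1/log n.
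- **Other algorithms.** Constant *random* noise is handled by the combinatorial and iterative algorithms of Mao, Rudelson and Tikhomirov [12], Mao, Wu, Xu and Yu [13], and Ding and Li [4].
- **Adversarial noise.** Li [9] matches Gaussian matrices at any constant correlation when a δn×δn principal minor is corrupted, with $\delta=o((\log n)^{-20})$.
- **Robust isomorphism.** O'Donnell, Wright, Wu and Zhou [15] showed that finding near-isomorphisms is hard in the worst case under Feige's hypothesis. They asked for more classes of graphs on which it is tractable.

### New results

Throughout, "w.h.p." means with probability tending to one as n→∞.

**Theorem 1 (Gaussian matrices).** There are absolute constants σ₀, δ > 0 such that the following hold w.h.p.

(a) If σ ≤ σ₀, then SDP(A,B) is exact.

(b) Let σ ≤ σ₀. Suppose an adversary overwrites up to δn entries in every row of A and of B with arbitrary values, keeping both symmetric. After all entries are clipped to $\pm\delta^{-1/4}n^{-1/2}$, the program is exact.

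(c) If σ ≥ 7, then no permutation is optimal for SDP(A,B).

**Theorem 2 (graphs).** For every α∈(0,1) there are δ, C > 0 with the following property. Let $n^{\alpha-1}\le p\le 1/2$. Then w.h.p. G ∼ G(n,p) satisfies both statements below.

(a) SDP(G₁,G₂), applied to adjacency matrices, is exact for *all* graphs G₁, G₂ that each differ from G in at most δnp pairs at every vertex.

(b) For *every* n-vertex graph H, rounding SDP(G,H) gives, in polynomial time, a bijection whose number of edge disagreements is at most C times the minimum.

Part (a) includes the correlated Erdős–Rényi model in which each copy keeps each edge of G with probability at least 1−δ/2. Its tolerance has the optimal order, because O(np) changes per vertex suffice to swap two vertices. Part (b) is a robust version of the theorem of Babai, Erdős and Selkow [1] that isomorphism is easy for almost all graphs.

To my knowledge, these are the first guarantees at constant noise for a convex relaxation in these models, and the first efficient guarantees against a constant fraction of adversarial edges. The constants σ₀ and δ that the proof gives are very small, and for purely random noise the algorithms of [4, 13] tolerate more. I do not determine the sharp constant or treat average degree $n^{o(1)}$.

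### The main inequality

For a feasible Y and a symmetric matrix M, put

$$\mu(Y)=\sum_i(1-Y_{ii,ii}),\qquad |M|_Y=\Big(\sum_{i,j,k,l}Y_{ij,kl}(M_{ik}-M_{jl})^2\Big)^{1/2}.$$

Call A **c-rigid** if $|A|_Y\ge c\sqrt{\mu(Y)}$ for every feasible Y. When Y comes from a permutation, μ counts the moved vertices, and the inequality expresses robust asymmetry as in [8, 15].

An **α-Wigner matrix** is a symmetric matrix with zero diagonal whose upper entries are independent, with mean 0, variance 1/n and absolute value at most $n^{-\alpha/2}$.

**Theorem 3.** For every α∈(0,1) there is c > 0 such that an α-Wigner matrix is c-rigid w.h.p. A GOE matrix is c-rigid w.h.p. for an absolute c > 0.

### The idea

Dym [5] proves exactness of the doubly stochastic relaxation for isomorphic graphs in two steps. First, a doubly stochastic matrix that fixes a vector must preserve its level sets. Second, this extra information reduces exactness to linear algebra.

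We apply a quantitative form of this argument to *pairs* of vertices. A feasible Y is a doubly stochastic matrix on pairs, and A is a vector indexed by pairs. If Y nearly fixes A, it nearly fixes every Lipschitz entrywise function of A. By semidefiniteness it also nearly fixes polynomials in A. Combining the two operations turns one random matrix into many matrices that behave as if independent. These have a constant joint spectral gap, which replaces the polynomially small eigenvalue gaps used in [10].

Several ingredients have precedents. At zero noise, closure under both operations underlies the work of Mančinska, Roberson and Varvitsiotis [11]. Spectral gaps for sums of tensor products come from the theory of quantum expanders; see [16]. We also use Chebyshev polynomials to count paths, as in [18], and Hermite expansions of entrywise functions, as in [3].

**Notation.** ‖M‖ is the operator norm, and r(M) is the largest Euclidean norm of a column of M. We write φ[M] for φ applied entrywise, and $(M\otimes N)_{ij,kl}=M_{ik}N_{jl}$.

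## 2. The feasible set

Fix a feasible Y and write $Y_{ij,kl}=\langle v_{ij},v_{kl}\rangle$. Put $x_{ij}=|v_{ij}|^2$ and $\varepsilon_i=1-x_{ii}$, so that $\mu=\sum_i\varepsilon_i$.

The constraints imply that x is doubly stochastic. They also imply that distinct vectors in one row or one column of the array $(v_{ij})$ are orthogonal. Hence the n vectors $\sum_jv_{ij}$ have length one. Their sum has length n, so they all equal one unit vector v₀. Likewise $\sum_iv_{ij}=v_0$ for each j. Therefore

$$\sum_lY_{ij,kl}=\langle v_{ij},v_0\rangle=x_{ij},\qquad \sum_{j,l}Y_{ij,kl}=\sum_{i,k}Y_{ij,kl}=1. \tag{1}$$

In particular, the additional constraints in the two formulations of [10] hold automatically.

Since $\langle v_0-v_{ii},v_0-v_{kk}\rangle$ is a sum of entries of Y, it is nonnegative. Thus

$$1-Y_{ii,kk}\le\varepsilon_i+\varepsilon_k. \tag{2}$$

If μ = 0, then $v_{ij}=\delta_{ij}v_0$ and $Y=Y^{\rm id}$. Finally, (1) gives

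$$\tfrac12|M|_Y^2=\|M\|_F^2-\langle M\otimes M,Y\rangle. \tag{3}$$

**Lemma 4.** The function $|\cdot|_Y$ is a seminorm on symmetric matrices with $|I|_Y=0$. Moreover:

(a) $|\varphi[M]|_Y\le \mathrm{Lip}(\varphi)\,|M|_Y$.

(b) $|M|_Y\le\sqrt{8\mu}\;r(M)$.

(c) $|M^s|_Y\le s\|M\|^{s-1}|M|_Y$ for s ≥ 1.

*Proof.* The seminorm property and (a) follow from Y ≥ 0.

For (b), discard the terms with (j,l) = (i,k), which vanish. By (1) and (2),

$$|M|_Y^2\le4\sum_{i,k}M_{ik}^2(1-Y_{ii,kk})\le8\mu\,r(M)^2 .$$

For (c), let $X^{(t)}_{ij}$ be the t-th coordinate of $v_{ij}$. The constraints say that $\sum_tX^{(t)}X^{(t)\top}=\sum_tX^{(t)\top}X^{(t)}=I$. So (3) becomes

$$|M|_Y^2=\sum_t\|MX^{(t)}-X^{(t)}M\|_F^2 .$$

This gives $|I|_Y=0$. It also gives (c), since $M^sX-XM^s=\sum_{a=0}^{s-1}M^a(MX-XM)M^{s-1-a}$. ∎

## 3. Rigidity implies recovery

Define

$$\mathrm{cost}(Y)=\sum Y_{ij,kl}(A'_{ik}-B'_{jl})^2 .$$

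By (1), solving SDP(A′,B′) is equivalent to minimizing this cost.

**Proposition 5.** Let A be c-rigid, and let A′ = A+E and B′ = A+F with E and F symmetric.

(a) If r(E), r(F) ≤ c/9, then SDP(A′,B′) is exact.

(b) Every feasible Y satisfies $c\sqrt\mu\le\sqrt{\mathrm{cost}(Y)}+\|E\|_F+\|F\|_F$.

*Proof.* (a) Let Δ = B′−A′. By (1) and (3),

$$\langle A'\otimes B',Y-Y^{\rm id}\rangle=-\tfrac12|A'|_Y^2+\sum Y_{ij,kl}(A'_{ik}-A'_{jl})\Delta_{jl}.$$

Terms with (i,k) = (j,l) vanish in the last sum. By Cauchy–Schwarz and (2), that sum is at most

$$|A'|_Y\Big(\sum_{j,l}\Delta_{jl}^2(1-Y_{jj,ll})\Big)^{1/2}\le|A'|_Y\sqrt{2\mu}\;r(\Delta).$$

If μ > 0, then rigidity, Lemma 4(b) and $3\sqrt8<9$ give

$$|A'|_Y\ge(c-\sqrt8\,r(E))\sqrt\mu>\sqrt{8\mu}\;r(\Delta).$$

So Y has strictly smaller value than $Y^{\rm id}$.

(b) Write $A_{ik}-A_{jl}=(A'_{ik}-B'_{jl})-E_{ik}+F_{jl}$. Apply the triangle inequality in the L² space with weights Y, and use (1). ∎

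**Proof of Theorem 1(a,b), given Theorem 3.** W.h.p. r(Z) ≤ 2, so (a) follows from Proposition 5(a) when σ ≤ c/18.

For (b), put $\tau=\delta^{-1/4}$. W.h.p. $n\sum_kA_{ik}^4\le4$ for every i. Clipping A at $\pm\tau/\sqrt n$ therefore changes it by at most 2/τ in the norm r.

Clipping is 1-Lipschitz, and after clipping each corrupted entry is off by at most $2\tau/\sqrt n$. So both inputs are within

$$2/\tau+2\sigma+2\tau\sqrt\delta=4\delta^{1/4}+2\sigma$$

of A in the norm r. This is at most c/9 when δ and σ₀ are small enough. ∎

**Proof of Theorem 2, given Theorem 3.** Apply the map $t\mapsto(t-p)/\sqrt{np(1-p)}$ to the off-diagonal entries of every adjacency matrix. This only rescales the cost, because $Y_{ij,kl}=0$ when exactly one of i = k and j = l holds. The graph G becomes an α-Wigner matrix A. W.h.p. A is c-rigid and G has maximum degree at most 2np.

In (a) we have r(E)², r(F)² ≤ 2δ, so Proposition 5(a) applies for small δ.

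For (b), let K be the minimum number of disagreements. For the analysis, label H so that the identity attains K. Then E = 0 and

$$\|F\|_F^2=\frac{2K}{np(1-p)}\le\frac{4K}{np}.$$

Compute a feasible Y whose cost is within $n^{-2}$ of the minimum. The ellipsoid method does this in polynomial time: the barycentre Y₀ of Section 7 is a relative interior point with inverse-polynomial slack. Match i to j whenever $x_{ij}>1/2$, and complete this partial matching to a bijection arbitrarily.

The resulting bijection moves at most 2μ vertices. Proposition 5(b) gives $c\sqrt\mu\le2\|F\|_F+1/n$. If K = 0, no vertex is moved. Otherwise $\|F\|_F\ge1/n$, so at most $72K/(c^2np)$ vertices are moved. Each moved vertex adds at most 4np disagreements, for a total of at most $(1+288/c^2)K$. ∎

## 4. Path matrices

In Sections 4–6, A is an α-Wigner matrix. Its entries satisfy

$$\mathbb E|A_{ik}|^\nu\le n^{-1-\alpha(\nu-2)/2}\qquad(\nu\ge2). \tag{4}$$

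We use the following bound of Bandeira and van Handel [2, Corollary 3.12 and Remark 3.13]. Let X be symmetric, with independent centred entries bounded by L, and suppose $\max_i\sum_k\mathbb EX_{ik}^2\le s^2$. Then, for an absolute constant C,

$$\mathbb P(\|X\|\ge4s+t)\le n\exp(-t^2/(CL^2)). \tag{5}$$

In particular, ‖A‖ ≤ 5 w.h.p.

A *path* has distinct vertices, and $A_\gamma$ denotes the product of the entries of A along γ. Let $P_s(i,k)=\sum_\gamma A_\gamma$, summed over paths from i to k with s edges. Thus P₀ = I and P₁ = A. Define polynomials by U₀ = 1, U₁ = t and $U_{s+1}=tU_s-U_{s-1}$.

**Lemma 6.** For each fixed s, w.h.p. $r(P_s-U_s(A))=o(1)$.

*Proof.* For s ≥ 1, the entry $(AP_s)(i,k)$ is a sum over walks $(i,w_0,\dots,w_s=k)$ in which w is a path and $w_0\ne i$. Separate the cases i∉w, i = w₁, and $i=w_t$ with t ≥ 2. This gives

$$AP_s=P_{s+1}+(1-s/n)P_{s-1}+R'+R'',$$

where

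$$R'(i,k)=\sum_{\gamma}\sum_{j\notin\gamma}(A_{ij}^2-1/n)A_\gamma .$$

Here γ runs over paths from i to k with s−1 edges. The entry R″(i,k) is a sum over walks with s+1 distinct edges, each containing a cycle.

Let R be R′ or R″. Fix k and an integer q ≥ 8+32/α. Expand $\mathbb E(\sum_iR(i,k)^2)^q$ as a sum over 2q-tuples of walks ending at k.

The union of such a tuple is a connected graph. Say it has a edges and v vertices other than k, so its cycle rank is z = a−v. Let $\nu_f$ be the total number of traversals of the edge f, and put $\xi=\sum_f(\nu_f-2)$.

A term vanishes unless every $\nu_f\ge2$. In that case it is $O(n^{-a-\alpha\xi/2})$, by (4) and Hölder's inequality. There are boundedly many patterns of coincidences among the vertices, and each is realized by at most $n^v$ tuples. So each pattern contributes $O(n^{-z-\alpha\xi/2})$.

- For R′, a term vanishes unless every edge carrying a factor $A_{ij}^2-1/n$ has $\nu_f\ge3$. These edges have total multiplicity at least 4q, so ξ ≥ 4q/3.
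- For R″, suppose z ≤ 3. The union then has at most 8 cycles, so one cycle lies in at least q/4 of the walks. Hence ξ ≥ q/4−2.

In all cases z+αξ/2 ≥ 4, so the expectation is $O(n^{-4})$. Markov's inequality and a union bound over k give r(R) = o(1) w.h.p.

The differences $\Delta_s=P_s-U_s(A)$ satisfy Δ₀ = Δ₁ = 0 and

$$\Delta_{s+1}=A\Delta_s-\Delta_{s-1}+(s/n)P_{s-1}-R'-R''.$$

Since $r(A\Delta_s)\le\|A\|\,r(\Delta_s)$, the lemma follows by induction. ∎

Now fix

$$\ell=\lceil2/\alpha\rceil,\qquad \beta=\frac1{12\ell^3}.$$

For an unordered pair e = {i,k}, put

$$M_e=M_{ik}=\theta\sqrt n\,P_\ell(i,k),\qquad \theta^2=\frac{n^{\ell-1}}{(n-2)(n-3)\cdots(n-\ell)}=1+o(1).$$

Products over paths with different edge sets are orthogonal. Hence $\mathbb EM_e=0$ and $\mathbb EM_eM_f=\delta_{ef}$. The next lemma shows that all higher joint cumulants are small.

**Lemma 7.** There is C = C(ℓ) such that, for large n, all b ≥ 3 and all pairs $e_1,\dots,e_b$ (repetitions allowed),

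$$|\mathrm{cum}(M_{e_1},\dots,M_{e_b})|\le(Cb^{\ell+1}n^{-\beta})^b .$$

*Proof.* By multilinearity, the cumulant equals

$$(\theta\sqrt n)^b\sum\mathrm{cum}(A_{\gamma_1},\dots,A_{\gamma_b}),$$

where $\gamma_t$ runs over paths of length ℓ joining the two vertices of $e_t$.

Let V₀ be the set of vertices of $e_1,\dots,e_b$. For a given tuple of paths, let a be the number of distinct edges and v the number of vertices outside V₀. With $\nu_f$ the multiplicity of the edge f, put $\xi=\sum_f(\nu_f-2)=b\ell-2a$.

A term vanishes unless both of the following hold:

(i) every $\nu_f\ge2$;

(ii) the paths cannot be split into two nonempty edge-disjoint families.

For any partition of the paths into blocks, (4) and α < 1 bound the product of the block moments by $n^{-a-\alpha\xi/2}$ in absolute value. The moment–cumulant formula then bounds the cumulant by $b^bn^{-a-\alpha\xi/2}$.

There are at most $((\ell+2)b)^{\ell b}$ coincidence patterns, each realized by at most $n^v$ tuples. It therefore suffices to prove

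$$b/2+v-a-\alpha\xi/2\le-\beta b. \tag{6}$$

Since $b/2=a/\ell+\xi/(2\ell)$ and α ≥ 2/ℓ, the left side of (6) is at most $-y-\xi/(2\ell)$, where $y=a-v-a/\ell$.

Reveal the paths in order, regarding V₀ as already seen. Suppose $\gamma_t$ brings $a_t$ new edges and $v_t$ new vertices. It contributes $a_t-v_t-a_t/\ell$ to y. Call it

- *old* if $a_t=0$;
- *fresh* if $v_t=\ell-1$;
- *mixed* otherwise.

Old and fresh paths contribute 0. A mixed path has $a_t\ge v_t+1$, because both edges at a new vertex are new. It therefore contributes at least 1/ℓ if $a_t<\ell$. If $a_t=\ell$, it has $v_t\le\ell-2$ and contributes at least 1.

So if there are w mixed paths, the left side of (6) is at most $-(w+\xi)/(2\ell)$. It remains to show that $b\le6\ell^2(w+\xi)$.

Call an edge *bad* if it first appears in a mixed path, and call a path bad if it contains a bad edge. There are at most ℓw bad edges. The number u of bad paths is at most their total multiplicity, so u ≤ 2ℓw+ξ.

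Every other path uses only edges of fresh paths. The interiors of the fresh paths are disjoint and avoid V₀, so such a path coincides with a fresh path. The paths that are not bad thus form edge-disjoint classes of identical paths. A class of size j contributes at least j−2 to ξ. If there are N classes, then

$$b\le u+2N+\xi .$$

If u = 0, then N = 1 by (ii), and ξ = ℓ(b−2) ≥ b/3. If u > 0, then by (ii) every class shares an edge with a bad path, so N ≤ ℓu. In that case

$$b\le(2\ell+1)(2\ell w+\xi)+\xi\le6\ell^2(w+\xi).$$

Both cases give the required bound. ∎

## 5. Comparison with independent Gaussians

Define the orthonormal Hermite polynomials by $\sum_dh_d(t)z^d/\sqrt{d!}=e^{zt-z^2/2}$. Let g and $(g_e)$ be independent standard Gaussians, and put $\kappa=n^{-\beta/2}$. Note that $\mathbb Eh_d(g+\kappa)=\kappa^d/\sqrt{d!}$.

**Lemma 8.** For large n, all pairs $e_1,\dots,e_s$ (repetitions allowed) and all degrees with $\sum_td_t\le\log^2n$,

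$$\Big|\mathbb E\prod_th_{d_t}(M_{e_t})\Big|\le\mathbb E\prod_th_{d_t}(g_{e_t}+\kappa).$$

In particular, the right side is nonnegative.

*Proof.* Give the index t a set of $d_t$ legs, and multiply both sides by $\prod_t\sqrt{d_t!}$. Let K be the joint cumulant generating function of $(M_{e_t})_t$.

Differentiating $\exp(K(z)-|z|^2/2)$ at zero expresses the left expectation as a sum over partitions of the legs. The weight of a partition is the product of the following block weights:

- a singleton has weight 0;
- a block of two legs has weight 1 if they belong to indices t ≠ t′ with $e_t=e_{t'}$, and weight 0 otherwise;
- a larger block has the corresponding joint cumulant as its weight.

The right side has the same expansion, except that singletons have weight κ and larger blocks have weight 0.

On the left, group the partitions by the set S of legs that lie in blocks of size at least 3. Put L = log² n. The set S has at most $L^{|S|}$ partitions. By Lemma 7, those into blocks of size at least 3 have total absolute weight at most

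$$(CL^{\ell+2}n^{-\beta})^{|S|}\le\kappa^{|S|}.$$

This is the weight on the right of making every leg in S a singleton. The pairings of the remaining legs have the same nonnegative weights on both sides. ∎

**Lemma 9.** Fix a polynomial f and a degree d ≥ 1. W.h.p.

$$\max_i\Big|\frac1n\sum_{k\ne i}f(M_{ik})-\mathbb Ef(g)\Big|=o(1),\qquad \max_{k\ne l}\Big|\frac1n\sum_{i\ne k,l}h_d(M_{ik})h_d(M_{il})\Big|=o(1).$$

*Proof.* By linearity we may take $f=h_d$. Fix an even integer q. Expanding and applying Lemma 8 bounds the q-th moment of either average by the same moment with each $M_e$ replaced by $g_e+\kappa$.

After this replacement the summands are independent, with mean O(κ) and bounded q-th moments. So the moment is $O((\kappa+n^{-1/2})^q)=O(\kappa^q)$. Take q large, and apply Markov's inequality and a union bound. ∎

Fix an integer m, and let 𝒟 be a set of m distinct degrees, all at least 2/β. For d∈𝒟, let $W_d$ have zero diagonal and off-diagonal entries

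$$W_d(i,k)=h_d(M_{ik})/\sqrt n .$$

For e = {i,k}, let $S_e$ be the matrix with ones at (i,k) and (k,i) and zeros elsewhere. Define

$$T=\frac1n\sum_{d\in\mathcal D}\sum_{e\ne f}h_d(M_e)h_d(M_f)\,S_e\otimes S_f .$$

This is $\sum_dW_d\otimes W_d$ with the terms e = f removed.

**Lemma 10.** W.h.p. $\|T\|\le C_0\sqrt m$, where C₀ is an absolute constant.

*Proof.* Let q be an even integer with log n ≤ q ≤ log n+2.

*Step 1: a bound for independent entries.* Let f be either one $h_d$ with d∈𝒟, or $\sum_{d\in\mathcal D}h_d$. Then $s^2=\mathbb Ef(g)^2$ equals 1 or m respectively. Let G(f) be the symmetric matrix with zero diagonal and entries $f(g_e+\kappa)/\sqrt n$. We claim that, for large n,

$$\mathbb E\|G(f)\|^q\le(6s)^q. \tag{7}$$

Split G(f) according to whether $|g_e|\le\log^2n$. The part with large $g_e$ is nonzero with probability at most $n^2e^{-(\log n)^4/2}$, and its Frobenius norm has $L^{2q}$ norm at most n. By Cauchy–Schwarz, its operator norm has $L^q$ norm o(1).

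The mean of the other part has norm o(1), because $\kappa^d\le1/n$ for d∈𝒟. After centring, its entries are at most $n^{-1/3}$ in absolute value, and its row variances are at most s²+o(1). By (5), its norm exceeds 5s with probability at most $e^{-\sqrt n}$, and it never exceeds n. This proves (7).

*Step 2: comparison.* Let $\tilde T$ be T with each $M_e$ replaced by $g_e+\kappa$. The matrices $S_e\otimes S_f$ have nonnegative entries, so tr $T^q$ is a nonnegative combination of products of Hermite polynomials. Each product has total degree O(log n). Lemma 8 gives

$$\mathbb E\operatorname{tr}T^q\le\mathbb E\operatorname{tr}\tilde T^q .$$

*Step 3: decoupling.* Colour each pair red or blue independently and uniformly. Let $\tilde T_{RB}$ keep only the terms with e red and f blue. Then $\tilde T=4\,\mathbb E_{\rm colours}\tilde T_{RB}$. By convexity of the Schatten norm,

$$\mathbb E\operatorname{tr}\tilde T^q\le4^q\,\mathbb E\operatorname{tr}\tilde T_{RB}^q .$$

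For a fixed colouring, we may take the variables in the second tensor factor from an independent copy $(g'_f)$. Now restore all omitted terms (e,f), including those with e = f. By the nonnegativity in Lemma 8, this can only increase the expected trace.

Write $G_d=G(h_d)$, and let $G'_d$ be the copy built from g′. We obtain

$$\mathbb E\operatorname{tr}T^q\le4^q\,\mathbb E\operatorname{tr}\Big(\sum_dG_d\otimes G'_d\Big)^q=4^q\sum_{d_1,\dots,d_q}\big(\mathbb E\operatorname{tr}G_{d_1}\cdots G_{d_q}\big)^2 .$$

*Step 4: summation.* Each number $\mathbb E\operatorname{tr}G_{d_1}\cdots G_{d_q}$ is nonnegative by Lemma 8. It is at most $n6^q$ by (7) and Hölder's inequality. The sum of these numbers is

$$\mathbb E\operatorname{tr}\Big(\sum_dG_d\Big)^q\le n(6\sqrt m)^q .$$

Hence $\mathbb E\|T\|^q\le n^2(144\sqrt m)^q$. Markov's inequality gives the lemma with $C_0=144e^4$. ∎

## 6. Proof of Theorem 3

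Choose m ≥ (8C₀)² and fix 𝒟. Then w.h.p. ‖T‖ ≤ m/8. Every event used below depends only on A, so all estimates hold simultaneously for all feasible Y.

**Step 1: some $W_d$ has large seminorm.** Put $w_{ik}=\sum_dW_d(i,k)^2$. By (3),

$$\frac12\sum_d|W_d|_Y^2=\sum_{i\ne k}w_{ik}(1-Y_{ii,kk}-Y_{ik,ki})-\langle T,Y\rangle. \tag{8}$$

Apply Lemma 9 to $\sum_dh_d^2$ and to its square. Uniformly in i, this gives $\sum_kw_{ik}=m+o(1)$ and $\sum_kw_{ik}^2=O(1/n)$. In particular, $\max w_{ik}=o(1)$.

By (1), $Y_{ii,kk}\le x_{ii}$ and $Y_{ik,ki}\le x_{ik}$. Also $\sum_{k\ne i}x_{ik}=\varepsilon_i$. So the first sum on the right of (8) is at least

$$\sum_i\sum_{k\ne i}w_{ik}(\varepsilon_i-x_{ik})\ge\sum_i\varepsilon_i\Big(\sum_kw_{ik}-\max_kw_{ik}\Big)\ge(m-o(1))\mu .$$

To bound ⟨T,Y⟩, write $v_{ij}=\delta_{ij}v_0+u_{ij}$. Then $\sum_{i,j}|u_{ij}|^2=2\mu$, and $\langle v_0,u_{kl}\rangle=x_{kl}$ for k ≠ l. By the definition of T,

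$$T_{ii,kk}=0,\qquad \sum_iT_{ii,kl}=\sum_d(W_d^2)_{kl}\quad(k\ne l).$$

Consequently,

$$\langle T,Y\rangle=2\sum_{k\ne l}x_{kl}\sum_d(W_d^2)_{kl}+\sum_{i,j,k,l}T_{ij,kl}\langle u_{ij},u_{kl}\rangle .$$

The first term is o(1)μ by Lemma 9. The second is at most 2μ‖T‖ ≤ mμ/4.

For large n, (8) therefore gives $\sum_d|W_d|_Y^2\ge m\mu$. Some d∈𝒟, possibly depending on Y, satisfies

$$|W_d|_Y\ge\sqrt\mu. \tag{9}$$

**Step 2: pass from $W_d$ to $P_\ell$.** Let D = max 𝒟, and let χ be clipping to [−τ,τ], where τ ≥ 1. There is K = K(𝒟) such that

$$|h_d(t)-h_d(\chi(t))|\le K|t|^{D+1}/\tau\qquad(t\in\mathbb R,\ d\in\mathcal D).$$

Define

$$\varphi_d(t)=h_d(\chi(\theta\sqrt n\,t))/\sqrt n,\qquad \hat W_d=\varphi_d[P_\ell]-\varphi_d(0)I .$$

Lemma 9 gives

$$r(W_d-\hat W_d)^2\le K^2\big(\mathbb Eg^{2D+2}+o(1)\big)/\tau^2 .$$

Fix a constant τ that makes this at most 1/32. By Lemma 4(b) and (9), $|\hat W_d|_Y\ge\sqrt\mu/2$.

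The functions $\varphi_d$ have Lipschitz constant at most $\Lambda=2\max_{d\in\mathcal D}\max_{|t|\le\tau}|h_d'(t)|$, which does not depend on n. Lemma 4(a) gives

$$|P_\ell|_Y\ge\frac{\sqrt\mu}{2\Lambda}.$$

**Step 3: pass from $P_\ell$ to A.** By Lemma 6, Lemma 4(b,c) and ‖A‖ ≤ 5,

$$|P_\ell|_Y\le|U_\ell(A)|_Y+o(1)\sqrt\mu\le C_\ell|A|_Y+o(1)\sqrt\mu .$$

Thus A is c-rigid with $c=1/(4\Lambda C_\ell)$, which depends only on α.

**The GOE case.** Set to zero the diagonal and all entries exceeding $n^{-1/3}$ in absolute value. The result is $s_nA^\circ$, where $s_n\to1$ is deterministic and A° is a ½-Wigner matrix. W.h.p. $A-s_nA^\circ$ is diagonal with entries o(1). Lemma 4(b) transfers rigidity from A° to A, with c halved. ∎

## 7. Failure at large noise: proof of Theorem 1(c)

Rescaling B does not change the optimizers, so replace it by the GOE matrix $\hat B=B/\sqrt{1+\sigma^2}$.

Given A, each $\langle A,XZX^\top\rangle$ is a centred Gaussian with variance $2\|A\|_F^2/n$. W.h.p. $\|A\|_F^2=(1+o(1))n$. By a union bound, w.h.p. every permutation has value at most

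$$\frac{\|A\|_F^2}{\sqrt{1+\sigma^2}}+O(\sqrt{n\log n})\le(50^{-1/2}+o(1))n<0.142\,n .$$

We construct a feasible point with larger value. Let J be the all-ones matrix and Q = I−J/n. The average of the feasible points given by permutations is

$$Y_0=\frac{J\otimes J}{n^2}+\frac{Q\otimes Q}{n-1}.$$

Let Σ have zero diagonal and off-diagonal entries sign$(A_{ik})$, and let $s_i$ be its row sums. Put

$$t_i=\frac1{n-2}\Big(s_i-\frac{\sum_js_j}{2n-2}\Big),\qquad S_{ik}=\Sigma_{ik}-t_i-t_k\ \ (i\ne k),\qquad S_{ii}=0 .$$

Then S has zero row sums, so $S=QSQ=Q(\Sigma+2\,\mathrm{diag}\,t)Q$.

W.h.p. $\max|t_i|=o(1)$ by Hoeffding's inequality, and $\|\Sigma\|=(2+o(1))\sqrt n$ by the theorem of Füredi and Komlós [7]. Hence

$$\|S\|\le(2+o(1))\sqrt n,\qquad \max|S_{ik}|\le1+o(1),\qquad \langle A,S\rangle=(\sqrt{2/\pi}+o(1))n^{3/2}.$$

Construct S′ from $\hat B$ in the same way, and set

$$Y=Y_0+0.24\,\frac{S\otimes S'}{n(n-1)} .$$

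This point is feasible for large n:

- The linear constraints hold because S and S′ have zero diagonals and zero row sums.
- Only entries with i ≠ k and j ≠ l change. They become $(1+0.24\,S_{ik}S'_{jl})/(n(n-1))>0$.
- The added matrix is supported on the range of Q⊗Q and has norm at most (0.96+o(1))/(n−1). So Y ⪰ 0.

The value of Y₀ is

$$\frac{\langle A,J\rangle\langle\hat B,J\rangle}{n^2}+\frac{\langle A,Q\rangle\langle\hat B,Q\rangle}{n-1},$$

which is o(n) w.h.p. So Y has value (0.48/π+o(1))n > 0.152 n, which exceeds the value of every permutation. ∎

## References

1. L. Babai, P. Erdős, S. Selkow. Random graph isomorphism. *SIAM J. Comput.* 9 (1980).
2. A. Bandeira, R. van Handel. Sharp nonasymptotic bounds on the norm of random matrices with independent entries. *Ann. Probab.* 44 (2016).
3. X. Cheng, A. Singer. The spectrum of random inner-product kernel matrices. *Random Matrices Theory Appl.* 2 (2013).
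4. J. Ding, Z. Li. A polynomial time iterative algorithm for matching Gaussian matrices with non-vanishing correlation, arXiv:2212.13677; and A polynomial-time iterative algorithm for random graph matching with nonvanishing correlation, *Math. Oper. Res.* (2026).
5. N. Dym. Exact recovery with symmetries for the doubly-stochastic relaxation. arXiv:1705.07765.
6. Z. Fan, C. Mao, Y. Wu, J. Xu. Spectral graph matching and regularized quadratic relaxations I, II. arXiv:1907.08880, 1907.08883.
7. Z. Füredi, J. Komlós. The eigenvalues of random symmetric matrices. *Combinatorica* 1 (1981).
8. J. H. Kim, B. Sudakov, V. Vu. On the asymmetry of random regular graphs and random graphs. *Random Structures Algorithms* 21 (2002).
9. Z. Li. Robust random graph matching in dense graphs via an approximate message passing type algorithm. arXiv:2412.16457.
10. S. Ling. On the exactness of SDP relaxation for quadratic assignment problem. arXiv:2408.05942.
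11. L. Mančinska, D. Roberson, A. Varvitsiotis. Graph isomorphism: physical resources, optimization models, and algebraic characterizations. *Math. Program.* (2024).
12. C. Mao, M. Rudelson, K. Tikhomirov. Exact matching of random graphs with constant correlation. *Probab. Theory Related Fields* (2023).
13. C. Mao, Y. Wu, J. Xu, S. Yu. Random graph matching at Otter's threshold via counting chandeliers. *STOC* 2023.
14. L. Massoulié, S. Varma, L. Vassaux, I. Waldspurger. Phase transition in convex relaxations for graph alignment. arXiv:2606.15581.
15. R. O'Donnell, J. Wright, C. Wu, Y. Zhou. Hardness of robust graph isomorphism, Lasserre gaps, and asymmetry of random graphs. arXiv:1401.2436.
16. G. Pisier. Random matrices and subexponential operator spaces. *Israel J. Math.* 203 (2014).
17. J. Povh, F. Rendl. Copositive and semidefinite relaxations of the quadratic assignment problem. *Discrete Optim.* 6 (2009).
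18. S. Sodin. Random matrices, nonbacktracking walks, and orthogonal polynomials. *J. Math. Phys.* 48 (2007).
19. S. Varma, I. Waldspurger, L. Massoulié. Graph alignment via Birkhoff relaxation. arXiv:2503.05323.
20. Q. Zhao, S. Karisch, F. Rendl, H. Wolkowicz. Semidefinite programming relaxations for the quadratic assignment problem. *J. Comb. Optim.* 2 (1998).
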